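\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sR}{{}^*\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fin}{\mathrm{Fin}}
\DeclareMathOperator{\wt}{wt}
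\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dft}{def}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Borel's lemma and o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Borel's lemma, every real formal power series is the Taylor series of a
smooth function. Divergent series have been realized in o-minimal structures
under hypotheses of summability, growth or transcendence, and the resulting
structures are often mutually incompatible.

We prove that no hypothesis is needed and that one structure suffices: there is
an o-minimal expansion of $\R_{an,\exp}$ in which every formal power series in
one variable is the Taylor series of a definable $C^\infty$ function. The
realization respects sums, products, derivation and composition up to a flat
error of one fixed order. In the proof, quasi-analyticity is replaced by a
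valuation inequality for approximate sums.

In particular, all formal curves are traced by curves definable in the same
o-minimal structure, and every smooth germ in one variable is a definable germ
plus a flat one.
\end{abstract}

\section{Introduction}

Let
\begin{equation}\label{eq:f}
f=\sum_{k\ge0}f_kx^k\in\R[[x]]
\end{equation}
be a formal power series, with no restriction on its coefficients. Borel's lemma
provides a $C^\infty$ function with Taylor series $f$. The usual construction
adds up infinitely many cut-off monomials and gives no control of oscillation.
We ask whether the function can be chosen \emph{definable in an o-minimal
structure}. In that case everything built from it by algebraic operations,
differentiation, composition and implicit equations is non-oscillating.

The answer is known to be positive for several kinds of divergent series. These
include the series that are multisummable in the positive real direction
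\cite{DS}, the Taylor series of functions in a quasi-analytic Denjoy--Carleman
class \cite{RSW}, and generic series \cite{LeG}. Rolin, Sanz and Sch\"afke
\cite{RSS} treat formal solutions of irregular singular systems
$x^{p+1}y'=A(x,y)$, under conditions on the eigenvalues and the Stokes
multipliers; see also \cite{LSS}. In all these works o-minimality is derived from
\emph{quasi-analyticity}: each identity between the series must hold between the
functions. This ties the method to series whose identities are understood.
Moreover, the structures obtained often have no common o-minimal expansion
\cite{RSW,RSS,LeG}.

Results about all series at once are of a different nature. The Taylor map of a
quasi-analytic Denjoy--Carleman class is never onto; see \cite{RaS,ElK} for
Carleman's theorem and related questions. The formal power series generate an
o-minimal structure on the field of Puiseux series \cite{LR}, but its theory has
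no model on the real field \cite{HP}. There are Hardy fields containing a copy of
the field of formal Laurent series \cite{AD}, but a Hardy field need not consist
of germs definable in an o-minimal structure \cite{RSS}. As far as we know, our
question was open even for one arbitrary series (\ref{eq:f}).

Our main result (Theorem \ref{main}) is that \emph{a single o-minimal expansion
of $\R_{an,\exp}$ realizes every series} (\ref{eq:f}) \emph{by a $C^\infty$
function, analytic off the origin}. The realization is compatible with the
operations of calculus up to an error $O(x^{\log\log(1/x)})$. Thus Taylor series
are never an obstruction to o-minimality, either for one function or for a
family. The structure defines flat functions, and we do not claim that formal
identities hold exactly in it.

The proof has two parts. The first is a summation of all formal series that is
exact up to a very small error (Theorem \ref{summation}). This error is not known
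to be tame. The second shows that explicit flat terms, larger than the error,
destroy all unwanted relations (Theorem \ref{schanuel}).

Section 2 contains the statements, an outline of the proofs and some
applications. Section 3 is purely formal. Theorem \ref{summation} is proved in
section 4, and Theorems \ref{schanuel} and \ref{main} in section 5.

\section{Results}

\subsection{Preliminaries}

An expansion of the real field is \emph{o-minimal} if its definable subsets of
$\R$ are finite unions of points and intervals. The structure $\R_{an}$ is
generated by the restricted analytic functions, and $\R_{an,\exp}$ by these and
$\exp$. We shall use Lion's criterion, which rests on Wilkie's theorem of the
complement \cite{Wil99}; see also \cite[Section 7]{CKP}.

\begin{theorem}[Lion \cite{Lion}]\label{lion}
For each $n$, let $\cG_n$ be an algebra of real analytic functions on $\R^n$
containing the affine functions. Suppose that the family $(\cG_n)$ is stable
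under partial derivatives, right composition with affine maps, and reciprocals of
nowhere vanishing functions. If every system of $n$ equations from $\cG_n$ has
finitely many non-singular solutions, then the family generates an o-minimal
structure.
\end{theorem}

Let $\sR$ be a non-principal ultrapower of $\R$, to which all real functions and
relations are extended, and let $\Fin$ be its ring of finite elements. We
identify the value group of $\sR$ with the real vector space $\Gamma=\sR/\Fin$.
Writing $[a]$ for the class of $a$, the valuation is $v(a)=[-\log|a|]$.

An \emph{an-field} is a finitely generated elementary extension $K$ of $\R_{an}$.
We denote by $\dim K$ its dimension over $\R$ in the sense of definable closure,
by $\Gamma(K)$ its value group, and we put
\[
\dft K=\dim K-\dim_\Q\Gamma(K).
\]
We need four standard facts.

\begin{itemize}
\item[(F1)] If $K\subset L$ are an-fields, then $0\le\dft K\le\dft L$. This is
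the valuation inequality \cite{Wil96,vdD}.

\item[(F2)] Let $\gq$ be a prime ideal of $\Fin$. The residue field $\sR_\gq$ of
the convex ring $\Fin_\gq$ is an elementary extension of $\R_{an}$, and the
residue map commutes with convergent power series. If $K\subset\sR$ is an
an-field, its residue field $K_\gq$ is the isomorphic image of an an-field
contained in $K\cap\Fin_\gq$ \cite{DL}. By (F1), it follows that
$\dft K_{\gq'}\le\dft K_\gq\le\dft K$ whenever $\gq\subset\gq'$.

\item[(F3)] Finitely many non-zero finite elements of an an-field $K\subset\sR$
are the values, at one tuple of at most $\dim K$ infinitesimals, of convergent
series of the form monomial times unit. This follows by transfer from the
uniformization and normal crossings theorems \cite[Theorems 0.1 and 4.4]{BM}.

\item[(F4)] For an an-field $K\subset\sR$, the $\R$-linear derivations $K\to\sR$
obeying the chain rule for all $\R_{an}$-definable $C^1$ functions form a vector
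space of dimension $\dim K$ over $\sR$. Indeed, their values on a basis of $K$ can
be prescribed freely and determine them.
\end{itemize}

\subsection{Statement of the results}

For $0<x<e^{-2}$ put
\[
w(x)=\log(1/x),\qquad \ell(x)=\log w(x),\qquad \psi=w\ell,\qquad
\omega(x)=e^{-\psi(x)}=x^{\log\log(1/x)},
\]
and let $x_0=e^{-3}$. The function $\omega$ is flat at $0$.

\begin{definition}
A \emph{summation} assigns to each $f\in\R[[x]]$ a real $C^\infty$ function $Sf$
on $[0,e^{-2})$, analytic off $0$, with Taylor series $f$. Its \emph{errors} are
the germs at $0^+$ of
\begin{gather*}
S(f+h)-Sf-Sh,\qquad S(fh)-Sf\cdot Sh,\qquad S(f')-(Sf)',\\
S(f\circ h)-Sf\circ Sh,\qquad S(A(x,h_1,\dots,h_r))-A(x,Sh_1,\dots,Sh_r).
\end{gather*}
In the second line, $h$ and the $h_i$ have no constant term, $h$ has a positive
leading coefficient, and $A$ is a convergent series.
\end{definition}

The errors of any summation are flat. The first theorem says that they can all be
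made flat of one fixed order, however fast the coefficients grow.

\begin{theorem}\label{summation}
There is a summation $f\mapsto\tilde f$ whose errors are all
$O(\exp(-w\ell^k))$ for every $k\in\N$.
\end{theorem}

From now on $\tilde f$ denotes the particular summation constructed in subsection
4.2. Choose real numbers $\beta_{f,m}$, for $f\in\R[[x]]$ and $m\ge1$, that are
algebraically independent over $\Q$ and satisfy $m!<\beta_{f,m}<m!+1$. This is
possible because $\R$ has transcendence degree $2^{\aleph_0}$. Put
\begin{equation}\label{eq:g}
g_f=\tilde f+\sum_{m\ge1}\omega^{\beta_{f,m}}.
\end{equation}
The added term is analytic on $(0,e^{-2})$, and each of its derivatives is
$O(\omega^\beta)$ for some $\beta>1$. So $f\mapsto g_f$ is again a summation. It
satisfies an inequality of Ax--Schanuel type (compare \cite{Ax}).

\begin{theorem}\label{schanuel}
Let $K\subset\sR$ be an an-field different from $\R$, and let $A\subset K$ be a
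$\Q$-vector space with $\exp A\subset K$. Let $\cT$ be a finite set of triples
$(f,k,x)$, stable under decreasing $k\in\N$, such that $x\in K$ is a positive
infinitesimal and $g_f^{(k)}(x)\in K$. Then
\[
\dim K>\dim_\Q[A]+\#\cT .
\]
\end{theorem}

Together with Lion's criterion, these theorems give the main result.

\begin{theorem}\label{main}
The expansion $\cR$ of $\R_{an,\exp}$ by all the functions $g_f|_{[0,x_0]}$,
$f\in\R[[x]]$, is o-minimal. Every formal power series in one variable is the
Taylor series of a $C^\infty$ function on $[-x_0,x_0]$ that is definable in $\cR$
and analytic off $0$. All errors of the summation $f\mapsto g_f$ are $O(\omega)$.
\end{theorem}

Here is an outline of the proofs. In section 3 we introduce a class of
\emph{operators} on formal series. It contains the operations of calculus, the
inverses of linear differential and dilation operators, and infinite sums of
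moderate growth. We choose, by Zorn's lemma, a maximal set $\cY$ of series
satisfying no operator relation. An implicit function theorem, in the spirit of
Maillet's theorem \cite{Mal}, shows that every series is the value of an operator
on $\cY$. Thus all the uncontrolled divergence is carried by series that satisfy
no identities.

In section 4 we realize the members of $\cY$ by contour integrals and sum the
operators by truncation. This yields Theorem \ref{summation}. It also yields, by
local uniformization, a version of (F1): up to the error, adjoining values of the
$\tilde f$ to $K$ never produces more than $\dim K$ independent valuations.

In section 5 we show that each triple of $\cT$ produces a new valuation, namely
that of one term in (\ref{eq:g}). If Theorem \ref{schanuel} failed, no room would
be left for iterated logarithms. This last argument goes back to Wilkie
\cite{Wil96}. The plan of verifying Lion's criterion in an ultrapower is also
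followed in \cite{CKP}, for Abel functions.

\subsection{Examples and applications}

\begin{example}[Formal curves]
Every formal curve in $\R[[x]]^n$, for every $n$, is the Taylor series of a
$C^\infty$ curve definable in $\cR$. Equivalently, every germ of a smooth curve
becomes definable in $\cR$ after a flat modification. By \cite{RSW}, a smooth germ
is a sum of two germs, each definable in its own o-minimal structure. Here one
summand lies in a fixed structure and the other is flat.

This applies to the mutually incompatible trajectories of \cite{RSS}, and to the
non-oscillating trajectory in $\R^5$ found there that is definable in no
o-minimal structure. After flat modifications they all belong to $\cR$, together
with all other smooth curves.
\end{example}

\begin{example}[Differential and functional equations]
Let $(f_1,\dots,f_r)$ be a formal solution, without constant term, of an arbitrary
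analytic system $x^{p+1}y'=A(x,y)$. The curve $H=(g_{f_1},\dots,g_{f_r})$ is
definable in $\cR$ and satisfies
\[
x^{p+1}H'=A(x,H)+\eps(x),\qquad \eps\text{ definable},\quad \eps=O(\omega).
\]
No assumption is made on the linear part or on the Stokes phenomenon. The same
holds for equations involving $y(qx)$ with $q>0$, $y(x/(1+x))$ or $y(x^2)$, and
for equations with divergent coefficients $a(x)$, once $a$ is replaced by $g_a$.
The germs definable in $\cR$ form a Hardy field, closed under composition, that
contains all these approximate solutions.
\end{example}

\begin{example}[Two variables]
Theorem \ref{summation} has no analogue in two variables, whatever flat bound
$\eta$ on $(0,1]$ is allowed. Suppose that a smooth function $F$ has Taylor series
$\sum a_kz^k$, where $z=x+iy$, and that $\bar\partial F=O(\eta(|z|))$. For small
$r$, Stokes' formula gives
\[
a_k=\frac1{2\pi i}\int_{|z|=r}\frac{F\,dz}{z^{k+1}}
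-\frac1\pi\iint_{|z|<r}\frac{\bar\partial F}{z^{k+1}}\,dx\,dy .
\]
Hence $|a_k|\le C^{k+1}(1+\sup_t\eta(t)t^{-k-1})$. For coefficients of faster
growth, the formal Cauchy--Riemann equations cannot be realized with error
$O(\eta)$.
\end{example}

\subsection{Open questions}

1) Is there a \emph{polynomially bounded} o-minimal structure realizing all of
$\R[[x]]$? In such a structure all errors would vanish.

2) Is there an o-minimal structure containing a summation that is exactly
compatible with sums, products and derivation?

3) Is $\cR$ model complete in a natural language? Is it exponentially bounded?

\section{Operators on formal power series}

The letters $c$ and $C$ denote positive real constants. They may change from line
to line, and they never depend on the truncation index $N\ge2$.

\subsection{Definitions}

We describe a multilinear operation by its effect on monomials. For instance,
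$y_1(x)\,y_2'(2x^2)$ sends $(x^{z_1},x^{z_2})$ to
$z_2\,2^{z_2-1}x^{-2+z_1+2z_2}$. It is given by a function of $z$ and by an
exponent that is affine in $z$.

A \emph{level} is a number $\sigma\in\N+\frac12$. Put
\[
Z_\sigma=\{z\in\C:\ |\Im z|\le\sqrt3\,(\Re z-\sigma)\}.
\]
An \emph{exponential polynomial} is a real polynomial in the $z_k$ and the
$e^{az_k}$, $a\in\R$. A \emph{symbol} of level $\sigma$ is a function $P$,
holomorphic near $Z_\sigma^d$, that is a quotient of two exponential polynomials.
For $d=0$ it is a real number. Giving a real value to one variable of a symbol
produces a symbol; if the denominator vanishes identically there, apply
l'H\^opital's rule. A non-zero exponential polynomial in one variable is
asymptotic in $Z_\sigma$ to its dominant term $az^ne^{bz}$. Consequently a symbol
vanishing at all large integer points is zero.

Let $s=(s_1,\dots,s_n)$ be variables, each declared either \emph{toric} or
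\emph{regular}. The first one, also written $t$, is toric and is called the
\emph{main variable}. Let $J$ be a finite set. A \emph{word} is a tuple
\[
\pi=(a_0;(j_1,a_1),\dots,(j_d,a_d)),\qquad d\ge0,\quad j_k\in J,\quad a_k\in\Q^n .
\]
The pairs $(j_k,a_k)$ are its \emph{slots} and $a_1,\dots,a_d$ its
\emph{multipliers}. We require that the multipliers be non-negative with zero
regular components, and that the regular components of $a_0$ lie in $\N$. The
\emph{exponent} of $\pi$ is
\[
\lambda_\pi(z)=a_0+z_1a_1+\dots+z_da_d .
\]
For real $b$ we abbreviate $\lambda_\pi(b,\dots,b)$ to $\lambda_\pi(b)$. The
\emph{weight} $\wt\lambda$ of $\lambda\in\C^n$ is the real part of its first
component, and $|\lambda|$ is its $\ell^1$ norm.

Consider families $G=(P_\pi)$ of symbols of level $\sigma$, with one variable for
each slot, that are invariant under simultaneous permutation of slots and
variables. The \emph{words of $G$} are those with $P_\pi\ne0$. For
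$0<r,\rho\le1$ put
\[
\|G\|_{N,r,\rho}=\sum_\pi\sup\bigl\{|P_\pi(z)\,(r,\rho,\dots,\rho)^{\lambda_\pi(z)}|:\
z\in Z_\sigma^d,\ \wt\lambda_\pi(z)\le N\bigr\}.
\]

\begin{definition}
The family $G$ is an \emph{operator} of level $\sigma$ if:
\begin{itemize}
\item[(O1)] Its multipliers lie in a set $M\Lambda$, where $M\subset\Q_{>0}$ has
finitely many elements below each bound and $\Lambda$ is a finite set of vectors
of positive weight.
\item[(O2)] Its words satisfy $\lambda_\pi(\sigma/2)\ge0$, and only finitely many
of them have $|\lambda_\pi(\sigma)|$ below a given bound.
\item[(O3)] For some $\rho$ and $C$, we have $\|G\|_{N,\rho,\rho}\le\exp(N^C)$ for
all $N$.
\end{itemize}
Its \emph{value} at a tuple $y=(y_j)_{j\in J}$ of series $y_j=\sum y_{j,k}x^k$ is
the series with non-negative rational exponents
\[
G(y)=\sum_\pi\ \sum_{k_1,\dots,k_d>\sigma}
P_\pi(k)\,y_{j_1,k_1}\cdots y_{j_d,k_d}\,s^{\lambda_\pi(k)} .
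\]
\end{definition}

By (O1) and (O2), every word of $G$ satisfies, on $Z_\sigma^d$,
\begin{equation}\label{eq:cone}
|\Im\lambda_\pi(z)|\le\sqrt3\,\Re\lambda_\pi(z)\ \text{ componentwise},\qquad
\wt\lambda_\pi(z)\ge c\sum_k\Re z_k .
\end{equation}
In particular, a word contributing to $\|G\|_{N,r,\rho}$ has at most $CN$ slots,
and $G(y)$ has finitely many terms of bounded degree. To verify (O3), it is enough
to bound $\|G\|_{N,r,\rho}$ by $\exp(N^C)$ for some $r$ of the form
$\exp(-N^{C'})$, because passing from $r$ to $\rho$ costs at most $r^{-N}$.

Operators are multiplied by concatenating slots, adding exponents, multiplying
symbols and symmetrizing. The seminorms above are submultiplicative, and
$G\mapsto G(y)$ is a homomorphism. In what follows symmetrization is understood;
it does not increase the seminorms.

Inserting a fixed polynomial in some of the slots produces an operator, since the
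seminorms are multiplied by at most $C^N$. In particular, given $y$ and
$\sigma'>\sigma$, we may split each sum over $k>\sigma$ into its parts $k<\sigma'$
and $k>\sigma'$ and carry out the first. This gives an operator of level
$\sigma'$ with the same value at $y$. We call this \emph{raising the level}. The
new words satisfy
\begin{equation}\labelformat{equation}{#1}\label{eq:raise}
\lambda_\pi(\sigma'/2)\ge\tfrac12(\sigma'-\sigma)(a_1+\dots+a_d).
\end{equation}

\subsection{A basis for all formal series}

Call a set $\cY\subset\R[[x]]$ \emph{independent} if $G(y)\ne0$ for every non-zero
operator $G$ in one variable and every tuple $y$ of distinct members of $\cY$. The
empty set is independent, and independence has finite character. \emph{We fix a
maximal independent set $\cY$.} The letter $y$ always denotes a tuple of distinct
members of $\cY$, which we enlarge when needed.

\begin{proposition}\label{basis}
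Every $f\in\R[[x]]$ equals $\Psi(y)$ for some operator $\Psi$ in one variable.
\end{proposition}

\begin{proof}
This is clear if $f\in\cY$. Otherwise, maximality gives an operator $\Phi\ne0$, of
some level $\sigma$, with $\Phi(y,f)=0$. The slots of the last argument are called
$f$-slots, the others $y$-slots.

\emph{Step 1: a relation with non-zero linear part.} Let $m_1<m_2<\cdots$ be the
multipliers of the $f$-slots. Write $\Phi(y;h_1,h_2,\dots)$ for the value obtained
by using the series $h_i$ in the $f$-slots of multiplier $m_i$.

There are polynomials $h_i$, almost all zero, for which the operator
$\Phi(\cdot\,;h_1,h_2,\dots)$ is non-zero. To see this, take a word $\pi$ of
$\Phi$, with $e$ $f$-slots, and integers $k_1,\dots,k_e>\sigma$ for these slots
such that $P_\pi(\cdot,k)\ne0$. Let $h_i$ be the sum of the $\eps_qx^{k_q}$ over
the $f$-slots $q$ of $\pi$ with multiplier $m_i$. In the resulting operator,
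consider the word obtained from $\pi$ by inserting $k$. Its symbol is a polynomial
in $\eps$, in which the coefficient of $\eps_1\cdots\eps_e$ is a positive multiple
of $P_\pi(\cdot,k)$. So a suitable real $\eps$ works.

By independence, $\Phi(y;h_1,h_2,\dots)\ne0$. The slots of multiplier $m_i$ only
affect terms of order at least $m_i\sigma/2$. Hence there is a least $i$ such that
$\Phi(y;h_1,\dots,h_i,f,f,\dots)\neq0$ for some polynomials $h_1,\dots,h_i$, and
$i\ge1$. Fix these polynomials. The map
\[
h\longmapsto\Phi(y;h_1,\dots,h_{i-1},f+h,f,f,\dots)
\]
vanishes at $0$, but not identically. Its first non-zero homogeneous part has some
degree $e\ge1$, and the associated multilinear form is non-zero on some monomials
$x^{k_1},\dots,x^{k_e}$. Insert $h_1,\dots,h_{i-1}$ in $\Phi$, differentiate with
respect to the $f$-slots of multiplier $m_i$ in the directions
$x^{k_2},\dots,x^{k_e}$, and divide all exponents by $m_i$. We obtain an operator,
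again called $\Phi$, with the following properties:
\begin{itemize}
\item $\Phi(y,f)=0$, and all $f$-slots have multiplier at least $1$;
\item the derivative $L$ of $\Phi$ at $(y,f)$ with respect to the $f$-slots of
multiplier $1$ is non-zero.
\end{itemize}
For $k>\sigma$ we have $L(x^k)=\sum_bQ_b(k)x^{k+b}$. The $Q_b$ are symbols, and
only finitely many $b$ lie below each bound. Let $b$ be least with $Q=Q_b\ne0$.

\emph{Step 2: a fixed point equation.} Take a level $\tau$ so large that
$|1/Q(z)|\le e^{C|z|}$ on $Z_\tau$, and raise the level to $\tau$. Call a word
\emph{simple} if its only slot is an $f$-slot of multiplier $1$. By (O1), in any
other word with an $f$-slot the sum of the multipliers is at least $1+c$, with $c$
independent of $\tau$. By (\ref{eq:raise}), such a word satisfies
$\lambda_\pi(\tau/2)\ge\tau/2+b+1$ if $\tau$ is large. It then contributes only to
those $Q_{b'}$ with $b'\ge b+1$. So there is exactly one simple word with
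$a_0\le b$; it has exponent $b+z$ and symbol $Q$.

Now raise the level of the $y$-slots alone to a much larger $\sigma'$. Let
$\lambda_\pi^*$ be the value of $\lambda_\pi$ with $\sigma'/2$ in the $y$-slots and
$\tau$ in the $f$-slots. By the above, there is $\eta>0$ such that
$\lambda^*_\pi\ge\tau+b+\eta$ for all words with an $f$-slot, except the word
carrying $Q$. For $\sigma'$ large, all words with a $y$-slot satisfy
$\lambda^*_\pi\ge\tau+b$. Since $\Phi(y,f)=0$, the same then holds for the words
without slots.

Remove the word carrying $Q$, and replace each remaining pair
$(\lambda_\pi,P_\pi)$ by
\[
\bigl(\lambda_\pi-b,\ -P_\pi/Q(\lambda_\pi-b)\bigr).
\]
This gives symbols, because $\lambda_\pi-b$ takes its values in $Z_\tau$. Let
$\Theta_0$ collect the words without $f$-slots and $\Theta_1$ the others. The tail
$h=\sum_{k>\tau}f_kx^k$ satisfies
\begin{equation}\label{eq:fix}
h=\Theta_0(y)+\Theta_1(y,h).
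\end{equation}
The words of $\Theta_0$ have $\lambda^*_\pi\ge\tau$. As the $f$-slots have
multipliers at least $1$, the words of $\Theta_1$ satisfy
\begin{equation}\label{eq:gain}
\Re\lambda_\pi(z)-\tau\ \ge\ \eta+\sum_{f\text{-slots }q}(\Re z_q-\tau)
\end{equation}
whenever $\Re z_q\ge\tau$ in the $f$-slots and $\Re z_q\ge\sigma'/2$ in the
$y$-slots. Thus $\Theta_1(y,\cdot)$ raises the order of differences by $\eta$. So
$h$ is the only solution of (\ref{eq:fix}) among the series with rational
exponents $\ge\tau$ and finitely many terms below each order.

\emph{Step 3: solution by an operator.} Put $\Psi_0=0$ and
$\Psi_{k+1}=\Theta_0+\Theta_1(\Psi_k)$. Here $\Theta_1(\Psi_k)$ is obtained by
replacing, in all possible ways, each $f$-variable $z_q$ by the exponent of a word
of $\Psi_k$, and multiplying by the symbol of that word. By induction all words of
$\Psi_k$ satisfy $\lambda_\pi(\sigma'/2)\ge\tau$, so this is meaningful. By
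(\ref{eq:gain}), the words of $\Psi_{k+1}-\Psi_k$ satisfy
$\lambda_\pi(\sigma'/2)\ge\tau+k\eta$. The limit $\Psi$ therefore exists and
satisfies (O2). Its multipliers are products of a multiplier of $\Phi$ and of
multipliers of $\Phi$ that are at least $1$, so (O1) holds. The value $\Psi(y)$
solves (\ref{eq:fix}), hence equals $h$.

It remains to prove (O3). Fix $N$. Let $B=\exp(N^C)$ bound the sum of the suprema
of the symbols of $\Theta_0$ and $\Theta_1$ on $\Re\lambda_\pi\le N$. Put
$|\Psi_k|=r^{-\tau}\|\Psi_k\|_{N,r,1}$. By (\ref{eq:gain}) and the bound on the
number of slots,
\[
|\Psi_{k+1}|\le B+r^\eta B\max(1,|\Psi_k|)^{CN}.
\]
With $r^\eta=(2B)^{-CN}$ we get $|\Psi_k|\le2B$ for all $k$, which gives (O3).
Adding the polynomial $f-h$ to $\Psi$ finishes the proof.
\end{proof}

\subsection{The algebras $\cA(s)$}

\begin{lemma}\label{unique}
If $G$ is a non-zero operator in any number of variables, then $G(y)\ne0$.
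\end{lemma}

\begin{proof}
For positive integers $b_i$, the substitution $s_i=x^{b_i}$ turns $G$ into an
operator in one variable. Fix a word $\pi$ of $G$, and keep the ratios $b_i/b_j$
in $[\frac12,2]$. By (O2), only finitely many words of $G$ can have the same image
as $\pi$ for such a $b$. For $b$ outside finitely many hyperplanes, no other word
does. The new operator is then non-zero, and independence applies.
\end{proof}

Let $\cA(s)$ be the algebra of those $F\in\R[[s]]$ that are values $G(y)$ of
operators. It contains the convergent series, and $\cA(x)=\R[[x]]$ by Proposition
\ref{basis}. By Lemma \ref{unique}, $F$ determines $G$ at each large level, and we
identify the two.

The words of $F$ of small weight have no slots, so they are terms of $F$ and have
integer exponents. Hence the words of weight $0$ form the series $F|_{t=0}$, which
converges by (O3), and all other words have weight at least some $\eta>0$. If
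$F(0)=0$, it follows that for each $\eps>0$ there are $\rho$ and $C$ with
\begin{equation}\label{eq:small}
\|F\|_{N,r,\rho}\le\eps\qquad\text{for all $N$ and all }r\le\exp(-N^C).
\end{equation}

A \emph{toric monomial} is a monomial in the toric variables. A substitution
$s=S(s')$ is \emph{admissible} if:
\begin{itemize}
\item each $S_i$ lies in $\cA(s')$ and has no constant term;
\item for toric $s_i$ we have $S_i=s'^{\,b_i}U_i$, where $s'^{\,b_i}$ is a toric
monomial, $U_i\in\cA(s')$ and $U_i(0)>0$;
\item the main variable $t'$ divides $s'^{\,b_1}$.
\end{itemize}

\begin{lemma}\label{closure}
Let $F\in\cA(s)$.
\begin{itemize}
\item[\rm(a)] If $S$ is admissible, then $F\circ S\in\cA(s')$. For convergent $F$,
the first condition on $S$ suffices.
\item[\rm(b)] If $s_i$ divides $F$ in $\R[[s]]$, then $F/s_i\in\cA(s)$.
\item[\rm(c)] Let $s=(s^\circ,u)$ with $u$ regular. Then $\partial_uF\in\cA(s)$ and
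$F|_{u=0}\in\cA(s^\circ)$. If $F(0)=0$ and $\partial_uF(0)\ne0$, the formal
solution $u=\varphi(s^\circ)$ of $F=0$ belongs to $\cA(s^\circ)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The convergent case follows from (\ref{eq:small}). In particular
$U_i=c_i\exp V_i$ with $c_i>0$, $V_i\in\cA(s')$ and $V_i(0)=0$. In general,
replace $s^\lambda$ in each word of $F$ by
\begin{equation}\label{eq:subst}
\prod_{s_i\text{ toric}}\Bigl(c_i^{\lambda_i}s'^{\,\lambda_ib_i}
\sum_{k\ge0}\frac{\lambda_i^k}{k!}V_i^k\Bigr)
\prod_{s_i\text{ regular}}S_i^{\lambda_i}.
\end{equation}
The result satisfies (O1) and (O2), and its value is $F\circ S$. Weights do not
decrease, since $t'$ divides $s'^{\,b_1}$. Let $\rho$ be as in (O3) for $F$. By
(\ref{eq:small}), choose $\rho'$ and $r=\exp(-N^C)\le\rho'$ so that
$c_i\rho'\le e^{-2}\rho$ and $\|V_i\|_{N,r,\rho'}\le\frac12$ for toric $s_i$, and
$\|S_i\|_{N,r,\rho'}\le\rho$ for regular $s_i$. By (\ref{eq:cone}) we have
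$|\lambda_i|^k/k!\le e^{2\Re\lambda_i}$. Hence
$\|F\circ S\|_{N,r,\rho'}\le2^n\|F\|_{N,\rho,\rho}$, which proves (O3).

(b) By (O1) and (\ref{eq:raise}), after raising the level, the $i$-th component of
$\lambda_\pi(\sigma/2)$ is at least $1$ for every word in which that component of
$\lambda_\pi$ is not constant. The words for which it is less than $1$ thus form
an operator whose value is the part of $F$ of degree less than $1$ in $s_i$. This
part is zero, so by Lemma \ref{unique} there are no such words. We may therefore
subtract $1$ from the $i$-th component of every exponent.

(c) The first two assertions are clear, after decreasing $\rho$. Write the
equation as $u=H(s^\circ,u)$, with $H\in\cA(s)$ and $H(0)=\partial_uH(0)=0$. Choose
a small $\delta$ such that the convergent series $H(0,u)$ has norm at most
$\delta/2$ at radius $\delta$. As in (\ref{eq:small}), choose $\rho$ and
$r=\exp(-N^C)$ so that the seminorm of $H-H(0,u)$, computed with the radii
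$(r,\rho,\dots,\rho,\delta)$, is at most $\delta/2$. The iterates $\varphi_0=0$,
$\varphi_{k+1}=H(s^\circ,\varphi_k)$ then satisfy
$\|\varphi_k\|_{N,r,\rho}\le\delta$. They have the same multipliers as $H$, and
they stabilize on the words with $|\lambda_\pi(\sigma)|$ below any given bound.
Their limit is an operator with value $\varphi$.
\end{proof}

\section{Approximate summation and a valuation inequality}

\subsection{Evaluation at infinitesimal points}

Let $x\in\sR$ be a positive infinitesimal, and write $w=w(x)$, $\ell=\ell(x)$. Put
\[
\gp=\{a:|a|<e^{-w\ell^{-k}}\text{ for some }k\in\N\},\qquad
\gn=\{a:|a|<e^{-w\ell^{k}}\text{ for all }k\in\N\}.
\]
These are prime ideals of $\Fin$. The positive elements of $\gp\setminus\gn$ form
the \emph{block} of $x$. Any of them defines the same two ideals, so the blocks
partition the positive infinitesimals into convex sets. The block of $x$ contains
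$\omega(x)$. We fix a block, and write $\equiv$ for congruence modulo $\gn$.

A \emph{cutoff} is a number $N\in\sR$ with $\ell^k<N<w^{1/k}$ for all $k\ge1$, for
instance the integer part of $e^{\sqrt\ell}$. If $N$ is a cutoff, so are $cN$ and
$N^c$. For positive $a\in\gp$ we have
\begin{equation}\label{eq:cut}
a^c\exp(N^C)\in\gp,\qquad a^N\exp(N^C)\in\gn,\qquad \exp(N^C)\,\gn\subset\gn .
\end{equation}

A \emph{chart} is a system of variables $s$ as in section 3, together with
infinitesimal values $\bar s$. We require that the toric values be positive and
outside $\gn$, and that $\bar t\in\gp$.

To each member $\sum a_kx^k$ of $\cY$ we attach the function
\[
Y(z)=\sum_{k\ge0}\frac{a_k}{z-k}\exp\bigl((k+|a_k|)(z^2-k^2)\bigr).
\]
It is meromorphic on $\C$, with residue $a_k$ at $k$. On $\partial Z_\sigma$ we
have $\Re z^2\le\frac32\sigma^2$. Hence $Y$ is bounded, away from its poles, on the
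region between any two contours $\partial Z_\sigma$ and $\partial Z_{\sigma'}$.

Let $F\in\cA(s)$ be represented at level $\sigma$. Let $\mu_j$ be the measure
$Y_j(z)\,dz/2\pi i$ on the positively oriented boundary $\partial Z_\sigma$. Define
a measure on the space of exponents, and its truncated integral, by
\[
\nu_F=\sum_\pi(\lambda_\pi)_*\bigl(P_\pi\,\mu_{j_1}\otimes\dots\otimes\mu_{j_d}\bigr),
\qquad F^{[N]}(s)=\int_{\wt\lambda<N}s^\lambda\,d\nu_F(\lambda).
\]
By (\ref{eq:cone}), a word contributing to $F^{[N]}$ has at most $CN$ variables,
each integrated against a mass at most $CN$. So (O3) gives
\begin{equation}\label{eq:mass}
\int_{\wt\lambda<N}|(\rho,\dots,\rho)^\lambda|\,d|\nu_F|\le\exp(N^C),
\end{equation}
even if absolute values are taken word by word. The function $F^{[N]}$ is real, by
symmetry under conjugation. By transfer, all this makes sense for nonstandard $N$.
Given a chart and a cutoff $N$, we put
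\[
\ev F=F^{[N]}(\bar s)\bmod\gn .
\]

\begin{lemma}\label{eval}
\begin{itemize}
\item[\rm(a)] The map $\ev$ depends neither on the cutoff nor on the level. It is a
homomorphism $\cA(s)\to\Fin/\gn$ that extends the evaluation of convergent series.
\item[\rm(b)] $\ev F$ is congruent to $F(0,\bar s_2,\dots,\bar s_n)$ modulo $\gp$.
\item[\rm(c)] Let $s$ and $s'$ be charts and let $s=S(s')$ be as in Lemma
\ref{closure}(a), with $\bar s_i\equiv\ev S_i$. Then $\ev(F\circ S)=\ev F$.
\end{itemize}
\end{lemma}

\begin{proof}
The words of positive weight contribute at most $\bar t^{\,\eta}\exp(N^C)\in\gp$.
This proves (b) and the finiteness of $F^{[N]}(\bar s)$. By (\ref{eq:cut}) and
(\ref{eq:mass}), \emph{any part of the integrals on which the weight lies between
two cutoffs belongs to $\gn$}. This gives independence of $N$. It also gives
multiplicativity, since $\nu_{FG}=\nu_F*\nu_G$.

To compare two levels $\sigma<\sigma'$, integrate instead over the words with
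$\wt\lambda_\pi(\sigma)<N$ and over $\Re z_k\le N$. This domain contains
$\{\wt<cN\}$ and is contained in $\{\wt\le CN^2\}$, so the result is unchanged
modulo $\gn$. In each variable, Cauchy's theorem replaces the truncated contour
$\partial Z_\sigma$ by the truncated contour $\partial Z_{\sigma'}$, the residues at
the integers between $\sigma$ and $\sigma'$, and two segments on $\Re z=N$. The
$Y_j$ are bounded on these segments, and the terms involving them have weight at
least $cN$, so they lie in $\gn$. The remaining terms are those of the operator
raised to level $\sigma'$, over a domain between the same two bounds. This proves
(a).

For (c), replace $F$, the $V_i$ and the regular $S_i$ by their truncated
integrals, compose these functions, and expand as in (\ref{eq:subst}). The
estimates (\ref{eq:small}) and Lemma \ref{closure}(a) apply equally to the
measures, by (\ref{eq:mass}). So we get an integral of total mass at most
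$\exp(N^C)$ at radii $(r,\rho',\dots,\rho')$, with $r=\exp(-N^{C'})$. Its part of
weight less than $N$ is $(F\circ S)^{[N]}$. The rest is bounded at $\bar s'$ by
$(\bar t'/r)^N\exp(N^C)\in\gn$.

Thus $\ev(F\circ S)$ is the class of $F^{[N]}(\hat s)$, where $\hat s$ consists of
the values of the truncated substitution. We have $\hat s_i\equiv\bar s_i$; for the
toric variables this uses $\ev U_i=c_i\exp(\ev V_i)$, which is the convergent case
of the present argument. The toric values are outside the prime ideal $\gn$, so
also $\log\hat s_i\equiv\log\bar s_i$ for them. Finally, the derivatives of
$F^{[N]}$ with respect to the regular variables and to the logarithms of the toric
ones are bounded by $\exp(N^C)$. Hence $F^{[N]}(\hat s)\equiv F^{[N]}(\bar s)$.
\end{proof}

\subsection{Proof of Theorem \ref{summation}}

Let $f\in\R[[x]]=\cA(x)$, and choose an operator representing it. Put
\[
F_k(x)=\int_{k\le\Re\lambda<k+1}x^\lambda\,d\nu_f(\lambda).
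\]
By (\ref{eq:cone}) and (\ref{eq:mass}), we have $|F_k(x)|\le M_k(e^2|x|)^k$ for
$|\arg x|\le1$ and $|x|<e^{-2}$, where $M_k=\exp((k+2)^C)$. Using Ritt's
convergence factors, define
\[
\tilde f(x)=\sum_{k\ge0}\bigl(1-e^{-1/(M_kx)}\bigr)F_k(x).
\]
The $k$-th term is bounded by $(e^2|x|)^k/|x|$. So $\tilde f$ is holomorphic in the
sector and real on $(0,e^{-2})$.

Let $x$ be a positive infinitesimal and $N$ an integer cutoff for its block. On
the disc of radius $x/2$ about $x$, the difference $\tilde f-f^{[N]}$ is bounded by
an element of $\gn$. Indeed, the terms with $k\ge N$ add up to at most
$(Cx)^N/x$. For $k<N$ we have $M_k\le x^{-1/4}$, so the exponential is at most
$\exp(-x^{-1/2})$. Put $\theta=x\,d/dx$. Applying $\theta$ to an operator
multiplies each symbol by the exponent. Cauchy's estimates therefore give, in the
one-variable chart with value $x$,
\begin{equation}\label{eq:tilde}
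\theta^j\tilde f(x)\equiv\ev(\theta^jf),\qquad\text{and hence}\qquad
\tilde f^{(j)}(x)\equiv\ev(f^{(j)}).
\end{equation}

By Lemma \ref{eval}(b), $\tilde f^{(j)}(x)$ is infinitely close to $f^{(j)}(0)$ for
every positive infinitesimal $x$. So $\tilde f$ extends to a $C^\infty$ function at
$0$, with Taylor series $f$. By (\ref{eq:tilde}) and Lemma \ref{eval}(a),(c), the
value of each error at $x$ lies in the ideal $\gn$ of $x$. As this holds for all
positive infinitesimals $x$, the theorem follows. \qed

\subsection{Local uniformization}

A chart $s'$ \emph{refines} a chart $s$ if it has at most as many variables and we
are given an admissible substitution $s=S(s')$ with $\bar s_i\equiv\ev S_i$.
Refinements can be composed, and they preserve evaluation by Lemma \ref{eval}(c).
A series is \emph{normal} if it is zero or a toric monomial times a unit of
$\cA(s)$. Normal series remain normal under refinement.

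\begin{lemma}\label{toric}
Given finitely many toric monomials, there is a refinement that keeps the regular
variables, in which the toric values have $\Q$-independent valuations and the
given monomials are, up to units, totally ordered by divisibility. If the
valuations were already independent, the substitution is monomial and injective on
exponents.
\end{lemma}

\begin{proof}
Finitely many positive elements of an ordered $\Q$-vector space are
$\N$-combinations of a basis of their span that consists of positive elements. To
see this, rescale a linear relation to the form
$\gamma_1+\dots+\gamma_a=\gamma_1'+\dots+\gamma_b'$ with $\gamma_1\ge\gamma_1'$, and
replace $\gamma_1$ by $\gamma_1-\gamma_1'$. This shortens the relation, so
eventually a generator disappears. At the end, clear denominators.

Apply this to the valuations of the toric values and to the positive differences
between valuations of the given monomials. Select toric variables whose valuations
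form a basis of the span. As new toric values take those products of rational
powers of the selected values that realize the new basis. They are infinitesimal
and outside $\gn$. Each selected variable becomes a monomial. Each other toric
variable becomes a monomial times $c_i+u_i$, with $c_i>0$ real and $u_i$ a new
regular variable. Since $\gp$ is prime, the monomial of $t$ contains a variable
with value in $\gp$, which we take as the main variable.
\end{proof}

The next proof is the classical one by Tschirnhausen transformations
\cite{BM,RSW,RS}, carried out along the given point.

\begin{proposition}\label{uniform}
Finitely many elements of $\cA(s)$ can be made normal by a refinement.
\end{proposition}

\begin{proof}
It suffices to treat one series $F$. We use induction on the number of variables,
and first apply Lemma \ref{toric}. Suppose that there is then no regular variable.
By Dickson's lemma, finitely many monomials of $F$ generate the ideal spanned by
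all its monomials. After ordering them by Lemma \ref{toric}, $F$ is normal by Lemma
\ref{closure}(b). This includes the case of one variable.

Now let $s=(s^\circ,u)$ with $u$ regular. The variable $u$ itself can be made
normal: substitute $u=0$ if $\bar u\in\gn$, and otherwise declare $\pm u$ toric.
Write $F=\sum F_k(s^\circ)u^k$. Finitely many $F_k$ generate the ideal of
$\R[[s^\circ]]$ spanned by all of them. By induction and Lemma \ref{toric}, a
refinement of $s^\circ$ makes these normal, with ordered monomials. Then $F=0$, or
$F$ is a toric monomial times some $H\in\cA(s)$ for which $H(0,u)$ has finite order
$e$. We make $H$ normal by induction on $e$, the case $e=0$ being trivial.

By Lemma \ref{closure}(c), we may translate $u$ by the solution of
$\partial_u^{e-1}H=0$. Then
\[
H=u^eU+\sum_{k\le e-2}H_k(s^\circ)u^k,\qquad U(0)\ne0,\quad H_k(0)=0 .
\]
Refine $s^\circ$ to make the $H_k$ normal. If they all vanish, it remains only to
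make $u$ normal. Otherwise, extract $e!$-th roots of the toric variables and apply
Lemma \ref{toric}. Each non-zero $H_k$ is now a unit times $m_k^{e-k}$, where the
$m_k$ are non-constant toric monomials and one of them, $m$, divides the others.

If $\bar u/\bar m$ is finite, substitute $u=m(a+u')$, where $a$ is its standard
part. Then $H=m^eH'$ with
\[
H'(0,u')=U(0)(a+u')^e+\sum_{k\le e-2}c_k(a+u')^k ,
\]
and the real numbers $c_k$ are not all zero. Such a polynomial has no root of
multiplicity $e$, so the order has dropped. If $\bar u/\bar m$ is infinite, then
$\bar u\notin\gn$. Declare $\pm u$ toric, and order $u$ and $m$ by Lemma
\ref{toric}. Then $u$ strictly divides $m$, so $H$ is $u^e$ times a unit and is
normal.
\end{proof}

\subsection{The valuation inequality}

Let $K\subset\sR$ be an an-field. For a block with ideals $\gn\subset\gp$, let $E$
be the subfield of $\sR_\gn$ generated by $K_\gn$ and by the classes of all
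$\tilde f^{(j)}(x)$, with $f\in\R[[x]]$, $j\in\N$ and $x\in K$ in the block. We call
$E$ the \emph{field of the block}. The valuation $v$ is well defined on the
non-zero elements of $\sR_\gn$.

\begin{proposition}\label{inequality}
Let $\gamma_1,\dots,\gamma_D\in\Gamma$. Suppose that each $\gamma_i$ lies in
$\Q\,v(E^\times)$, where $E$ is the field of some block meeting $K$. Then
\[
\dim_\Q\Bigl(\Gamma(K)+\sum_i\Q\gamma_i\Bigr)\le\dim K .
\]
\end{proposition}

\begin{proof}
Fix a block meeting $K$ and put $n=\dim K_\gn$. We claim that
\begin{equation}\label{eq:block}
\dim_\Q\Q\,v(E^\times)\le n-\dft K_\gp .
\end{equation}
It suffices to consider finitely many non-zero elements of $E$ that are polynomials
in the classes of some $\tilde f^{(j)}(x_i)$ and in finite elements of $K_\gn$. We
may assume that at least one point $x_i$ occurs. By (F2), lift $K_\gn$ to an
an-field in $K$. By (\ref{eq:tilde}) and Lemma \ref{eval}(c), replacing $x_i$ by
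its lift does not change the classes $\tilde f^{(j)}(x_i)$.

Apply (F3) to the lifted $x_i$, to the lifted coefficients, and to finite elements
whose residues generate $K_\gp$. They become convergent series in at most $n$
infinitesimals, and each $x_i$ is a monomial times a unit. The variables in these
monomials have values outside $\gn$. We make them positive and declare them toric.
The construction of Lemma \ref{toric} orders the monomials of the $x_i$. The least
of them contains a variable with value in $\gp$, which we take as the main
variable. We now have a chart in which each $x_i$ is an admissible substitution
into a series of one variable.

By (\ref{eq:tilde}) and Lemma \ref{eval}, all the elements considered are values of
series in $\cA(s)$. By Proposition \ref{uniform}, we may assume that these series
are normal. The valuations in question then lie in the span of the valuations of
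the toric values.

Let $e$ be the number of variables with value in $\gp$. The residues of the other
values generate an an-field $L\subset\sR_\gp$ with $\dim L\le n-e$. By Lemma
\ref{eval}(b), $L$ contains the generators of $K_\gp$. By (F1), the span therefore
has dimension at most
\[
e+\dim_\Q\Gamma(L)\le n-\dft L\le n-\dft K_\gp .
\]
This proves (\ref{eq:block}).

Since $v(E^\times)$ contains $\Gamma(K_\gn)$, which is a subspace of $\Gamma(K)$,
the $\gamma_i$ belonging to one block span a space of dimension at most
$\dft K_\gn-\dft K_\gp$ modulo $\Gamma(K)$. The ideals of the finitely many blocks
involved form a chain $\gp_1\supset\gn_1\supset\gp_2\supset\gn_2\supset\cdots$. By
(F2), the sum of these differences is at most $\dft K$.
\end{proof}

\section{Flat perturbations and o-minimality}

\subsection{Proof of Theorem \ref{schanuel}}

Put $D=\#\cT$ and suppose, for a contradiction, that
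\begin{equation}\label{eq:contra}
\dim K\le\dim_\Q[A]+D .
\end{equation}
Note that $[A]\subset\Gamma(K)$, because $[a]=v(e^{-a})$.

\emph{Step 1: adjoining exponentials and logarithms.} Suppose that $b\in K$ or
$e^b\in K$. To \emph{adjoin} $b$ is to replace $A$ by $A+\Q b$ and $K$ by the
an-field generated by $K$, $b$ and $e^b$. This preserves (\ref{eq:contra}). Indeed,
if $[b]\in[A]$, then $b$ differs from an element of $A$ by a finite element. As
$\exp$ is definable in $\R_{an}$ on bounded intervals, $K$ does not change. If
$[b]\notin[A]$, then $\dim_\Q[A]$ increases by $1$ and $\dim K$ by at most $1$.

We adjoin successively $w(x)$, $\ell(x)$ and $\psi(x)$ for all points $x$ occurring
in $\cT$.

\emph{Step 2: merging close points.} For each $f$, call two points $x,x'$ occurring
with $f$ \emph{close} if $|x-x'|\le\omega(x)^q$ for all $q\in\N$. This is an
equivalence relation. Suppose that a class carries $d$ triples, and choose a point
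$x$ in it. The divided differences of $g_f$ of orders $k<d$, at the points of the
class counted with multiplicity, belong to $K$. Since $g_f$ is $C^\infty$ on
$[0,x_0]$, they differ from $g_f^{(k)}(x)/k!$ by less than every power of
$\omega(x)$.

Let $\partial=d/d\psi=-(1+\ell)^{-1}\theta$. The coefficients of $\partial^k$ are
polynomials in $x$, $1/w$ and $1/(1+\ell)$, so their values are finite elements of
$K$. Replace the triples of each class by $(f,0,x),\dots,(f,d-1,x)$. We still have
$D$ triples, and distinct points occurring with the same $f$ are no longer close.
For each triple there is now $a_{f,k,x}\in K$ with
\begin{equation}\label{eq:approx}
|a_{f,k,x}-\partial^kg_f(x)|\le\omega(x)^q\qquad\text{for all }q\in\N .
\end{equation}

\emph{Step 3: $D$ independent valuations.} Divide the triples into \emph{packets}.
Two triples are in the same packet if they have the same $f$ and the ratio of their
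values of $\psi$ is neither infinite nor infinitesimal. We write $x\in I$ if the
point $x$ occurs in the packet $I$, and we choose $x_I\in I$.

Let $W\subset[A]$ be the $\Q$-span of all the $[\psi(x)]$. For $x\in I$, the class
$[\psi(x)]$ is not in the span of those $[\psi(x')]$ for which $\psi(x')/\psi(x)$ is
infinitesimal. So there is a $\Q$-linear form $\chi_I$ on $W$ that vanishes on this
span and satisfies
\[
\chi_I[\psi(x_I)]=1,\qquad \chi_{I,x}:=\chi_I[\psi(x)]\ne0\quad(x\in I).
\]

Let $m_0$ be a large integer. For each $f$, list its packets in order of decreasing
size of $\psi$. Assign to them consecutive intervals $J_I$ of integers, with
$\#J_I=\#I$, starting at $m_0+1$. For each packet $I$, with series $f$, and each
$x\in I$, adjoin the following elements of $K$:
\[
\beta_{f,m}\psi(x)\quad(m<\min J_I),\qquad\qquad
\beta_{f,m}\bigl(\psi(x)-\chi_{I,x}\psi(x_I)\bigr)\quad(m\in J_I).
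\]
Put $\xi_{I,m}=\omega(x_I)^{\beta_{f,m}}$ for $m\in J_I$. There are $D$ of these
elements, and
\begin{equation}\label{eq:xi}
\omega(x)^{\beta_{f,m}}=c_{x,m}\,\xi_{I,m}^{\chi_{I,x}},\qquad c_{x,m}\in K
\qquad(x\in I,\ m\in J_I).
\end{equation}

We claim that, for $m_0$ large, \emph{the $v(\xi_{I,m})$ are $\Q$-independent modulo
$[A]$}. Let $A_0$ be the space $A$ as it was before this step. Choose a basis of
the real span of $[A_0]$. The coordinates of the elements of $[A_0]$ lie in a
finitely generated subfield $\mathbf k$ of $\R$. Let $f$ range over the finitely
many series in $\cT$. The transcendence degree of
$\mathbf k(\beta_{f,m}:m\le m_0)$ over $\Q(\beta_{f,m}:m\le m_0)$ is non-increasing
in $m_0$, hence eventually constant. From then on, the $\beta_{f,m}$ with $m>m_0$
are algebraically independent over $\mathbf k(\beta_{f,m}:m\le m_0)$.

In a relation $\sum q_{I,m}\beta_{f,m}[\psi(x_I)]\in[A]$ with rational $q_{I,m}$, we
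may thus compare the coefficients of each $\beta_{f,m}$, $m\in J_I$. The adjoined
elements with this factor come from $I$ or from later packets of $f$, so their
classes lie in $\beta_{f,m}\ker\chi_I$. Therefore $q_{I,m}=0$, as claimed.

\emph{Step 4: these valuations come from the fields of the blocks.} Fix a packet
$I$, and drop $I$ and $f$ from the notation $J_I$, $\chi_{I,x}$, $\xi_{I,m}$,
$\beta_{f,m}$. The points of $I$ lie in one block; let $E$ be its field. Put
$\omega_I=\omega(x_I)$ and $m_1=\max J$. Since distinct points of $I$ are not close
and $|\psi'|\ge1$, there is an integer $q$, independent of $m_0$, such that
\[
\psi(x_I)/q\le\psi(x)\le q\,\psi(x_I),\qquad |\psi(x)-\psi(x')|\ge\omega_I^{\,q}
\qquad(x,x'\in I,\ x\ne x').
\]
For $(f,k,x)\in I$ let
\[
r_{k,x}=a_{f,k,x}-\partial^k\tilde f(x)-\sum_{m<\min J}(-\beta_m)^k\omega(x)^{\beta_m}.
\]
Its class modulo $\gn$ lies in $E$. By (\ref{eq:g}) and (\ref{eq:approx}),
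\begin{equation}\label{eq:tail}
\Bigl|r_{k,x}-\sum_{m\in J}(-\beta_m)^k\omega(x)^{\beta_m}\Bigr|
\le\eps:=\omega_I^{(m_1+1)!/q}.
\end{equation}
Consider the square system in the unknowns $u_m$, $m\in J$:
\begin{equation}\label{eq:system}
\sum_{m\in J}(-\beta_m)^k\omega(x)^{\beta_m}(1+u_m)^{\chi_x}=r_{k,x},
\qquad(f,k,x)\in I .
\end{equation}
Its Jacobian determinant $\Delta$ at $u=0$ is a non-zero rational multiple of the
determinant of the matrix $\bigl((-\beta_m)^ke^{-\beta_m\psi(x)}\bigr)$. To bound
it, recall the Harish-Chandra--Itzykson--Zuber formula \cite{IZ}: for real
$\beta_1,\dots,\beta_d$ and $\psi_1,\dots,\psi_d$,
\[
\bigl|\det(e^{-\beta_m\psi_i})\bigr|=c_d\prod_{m<m'}|\beta_m-\beta_{m'}|
\prod_{i<i'}|\psi_i-\psi_{i'}|
\int_{U(d)}\exp\Bigl(-\sum_{m,i}\beta_m\psi_i|U_{mi}|^2\Bigr)dU ,
\]
with $c_d>0$. For positive data the integrand is at least
$\exp(-\max_i\psi_i\sum_m\beta_m)$. Letting nodes coalesce and using transfer, we
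obtain
\[
|\Delta|\ge\omega_I^{\,q'm_1!},
\]
where $q'$ depends only on $q$ and $D$. For $m_0$ large, $\eps/\Delta^2$ is therefore
infinitesimal. The first and second derivatives of (\ref{eq:system}) are finite
near $u=0$. By (\ref{eq:tail}) and Newton's method, (\ref{eq:system}) has an
infinitesimal solution $u$, at which the Jacobian determinant is $\Delta$ times a
number infinitely close to $1$.

By (\ref{eq:xi}), the numbers $X_m=\xi_m(1+u_m)$ solve
\[
\sum_{m\in J}(-\beta_m)^kc_{x,m}X_m^{\chi_x}=r_{k,x},\qquad(f,k,x)\in I .
\]
The $c_{x,m}$, the $X_m$ and the Jacobian determinant of this system lie, in
absolute value, between two real powers of $\omega_I$. They are thus units of
$\Fin_\gn$. Hence the classes of suitable roots of the $X_m$ form a non-singular
solution of a square system of Laurent polynomial equations over $E$, and they are
algebraic over $E$. It follows that $v(\xi_m)=v(X_m)\in\Q\,v(E^\times)$.

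\emph{Step 5: conclusion.} Proposition \ref{inequality} and (\ref{eq:contra}) give
\[
\dim_\Q\Bigl(\Gamma(K)+\sum\Q\,v(\xi_{I,m})\Bigr)\le\dim_\Q[A]+D .
\]
By Step 3, the subspace $[A]+\sum\Q\,v(\xi_{I,m})$ already has this dimension, so it
contains $\Gamma(K)$. Now $A\subset K$, and $v(\xi_{I,m})$ is the class of
$\beta_{f,m}\psi(x_I)\in K$. Hence $\Gamma(K)\subset[K]$. In other words, the
logarithm of each positive element of $K$ differs from an element of $K$ by a finite
amount.

As $K\ne\R$, it contains a positive infinite element $b_0$. We obtain positive
infinite $b_1,b_2,\ldots\in K$ with $b_{i+1}-\log b_i$ finite. Their valuations are
$\Q$-independent, which contradicts (F1). \qed

\subsection{Proof of Theorem \ref{main}}

Let $\cH_n$ be the algebra of functions on $\R^n$ generated by the analytic
functions definable in $\R_{an}$ and by the functions
\[
e^{l},\qquad g_f^{(k)}\Bigl(\frac{x_0}{1+l^2}\Bigr)
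\qquad(l\text{ affine},\ f\in\R[[x]],\ k\in\N).
\]
Let $\cG_n$ consist of the quotients $P/Q$ with $P,Q\in\cH_n$ and $Q$ nowhere zero.
This family has the stability properties required in Theorem \ref{lion}, and it
generates $\cR$. Denominators do not affect non-singular zeros. So we must show that
every $P=(P_1,\dots,P_n)\in\cH_n^n$ has finitely many non-singular zeros.

If not, $P$ has a non-singular zero $z\in(\sR)^n\setminus\R^n$. Let $K$ be the
an-field generated by $z$, by the values $e^{l(z)}$ and $g_f^{(k)}(x)$ occurring in
$P(z)$, and by the corresponding derivatives of $g_f$ of lower order. Let $A$ be the
$\Q$-span of the exponents $l(z)$. Let $\cT$ be the set of those triples $(f,k,x)$
just used for which $x$ is infinitesimal. Choose $a_1,\dots,a_e\in A$ whose classes
form a basis of $[A]$.

By Theorem \ref{schanuel} and (F4), there is a non-zero derivation
$\delta:K\to\sR$, obeying the chain rule for $\R_{an}$, such that
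\[
\delta(e^{a_i})=e^{a_i}\delta a_i\quad(1\le i\le e),\qquad
\delta\bigl(g_f^{(k)}(x)\bigr)=g_f^{(k+1)}(x)\,\delta x\quad((f,k,x)\in\cT).
\]
The first rule extends to all $a\in A$, since $a$ is a rational combination of the
$a_i$ plus a finite element of $K$. The second holds automatically when $x$ is not
infinitesimal, since $g_f$ is analytic near the standard part of $x$. Applying
$\delta$ to $P(z)=0$ now gives $dP(z)\,\delta z=0$, so $\delta z=0$. Then $\delta$
kills all the generators of $K$, a contradiction. Hence $\cR$ is o-minimal.

Given $f$, let $f^-(x)=f(-x)$. The function equal to $g_f(x)$ for $x\ge0$ and to
$g_{f^-}(-x)$ for $x\le0$ is definable and $C^\infty$ on $[-x_0,x_0]$. It is analytic
off $0$ and has Taylor series $f$.

Finally, $g_f-\tilde f$ and its derivative are $O(\omega^\beta)$ for some $\beta>1$,
and $\omega(Cx)^\beta=O(\omega(x))$ for every $C>0$. With Theorem \ref{summation},
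this shows that all errors of $f\mapsto g_f$ are $O(\omega)$. \qed

\end{document}
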